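# A characterization of geometrically finite meromorphic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cui and Tan extended Thurston's characterization of rational maps to branched coverings whose infinite critical orbits converge to attracting or parabolic cycles. We remove from their theorems the finiteness of the degree and of the set of singular values. A geometrically finite topological meromorphic map with infinite postsingular set is equivalent to a holomorphic map if and only if it has neither a Thurston obstruction nor a connecting arc. The realization is unique. There is no restriction on the order, the asymptotic values or the local degrees.

Subject class: Primary 37F20; Secondary 37F10, 30F60.

## 1. Introduction

Thurston's theorem [DH1] decides by a combinatorial test whether a postcritically finite branched covering of the sphere is equivalent to a rational map. Cui and Tan [CT1], and independently Zhang and Jiang [ZJ], showed that the same test works when the infinite critical orbits converge to attracting cycles. Cui and Tan [CT2] later admitted parabolic cycles, which bring a second kind of obstruction, the connecting arcs.

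These theorems concern maps of finite degree. In infinite degree, the postsingularly finite case was treated for exponential maps in [HSS] and recently for all entire maps by van Strien [vS]. An extension to postsingularly finite meromorphic maps has been announced; see [DD, §1]. The results for infinite singular orbits apply to special classes. Drach and Dudko [DD] realize Yoccoz combinatorics by entire maps of finite order, without asymptotic values and with a restricted line complex. Bogdanov [B] studies escaping singular orbits.

In this paper we characterize all geometrically finite maps with infinite postsingular set, whether rational, entire or meromorphic.

**Statements**

Homeomorphisms preserve orientation. A *topological meromorphic map* is a composition $G=g_0\circ\xi$, where $\xi$ is a homeomorphism of $\overline{\mathbb C}$ and $g_0$ is rational of degree at least 2 or transcendental meromorphic. In the transcendental case $\xi(\infty)=\infty$, and $G$ is defined on $\mathbb C$. Every branched covering of degree at least 2 has this form, and so must any map that is equivalent to a holomorphic one.

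A *singular value* is a point with no evenly covered neighborhood. The *postsingular set* $P=P_G$ is the closure of the union of the forward orbits of the singular values, with $\infty$ added in the transcendental case. Its accumulation set is $P'$. We call $G$ **geometrically finite** if:

1. $G$ is defined and holomorphic near $P'$.
2. There are finitely many (super)attracting or parabolic cycles in $P'$ such that the singular set is the union of a compact subset of their basins and a finite set of points with finite orbits.
3. Every attracting petal of these parabolic cycles meets $P$.

In finite degree these are the semi-rational maps of [CT2]. For entire functions this is the usual notion [MB]. Let $\Pi$ be the set of points of the parabolic cycles in (2). A *petal* will mean a half-plane $\{\operatorname{Re}w>c\}$ in an attracting Fatou coordinate.

Two such maps $G_1,G_2$ are **c-equivalent** if there are homeomorphisms $\phi,\psi$, and an open set $U_0$ containing $P'_{G_1}\setminus\Pi$ and a petal in each attracting direction, such that:

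- (a) $\phi\circ G_1=G_2\circ\psi$;
- (b) $\phi$ is holomorphic in $U_0$;
- (c) $\phi$ and $\psi$ are isotopic rel $P_{G_1}\cup\overline{U_0}$.

Then $\phi$ matches the parabolic cycles and their petals, and it is a translation in attracting Fatou coordinates (see [CT2, §§2–3]).

A *multicurve* $\Gamma$ is a finite family of disjoint, pairwise non-homotopic Jordan curves in $\overline{\mathbb C}\setminus P$, each *essential*, that is, with at least two points of $P$ on either side. A *closed lift* of a curve is a component of its preimage that is a Jordan curve. Set
$$T_\Gamma(\gamma,\gamma')=\sum_\delta\frac1{\deg(G:\delta\to\gamma')},$$
summed over the closed lifts $\delta$ of $\gamma'$ homotopic to $\gamma$. We call $\Gamma$ a **Thurston obstruction** if $T_\Gamma$ has spectral radius at least 1. Requiring $\Gamma$ to be stable would not change the theorem below (see [CT1, §4.1]).

A **connecting arc** is an open arc $\beta\subset\overline{\mathbb C}\setminus P$ with endpoints in $\Pi$ such that:

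- $\beta$ misses some petal in each attracting direction;
- its endpoints are distinct, or both sides of $\overline\beta$ meet $P$;
- $\beta$ is isotopic rel $P$ to a component of $G^{-k}(\beta)$ for some $k\ge1$.

**Theorem 1.1.** *Let $G$ be a geometrically finite map with $P'_G\neq\emptyset$. Then $G$ is c-equivalent to a rational or transcendental meromorphic map if and only if it has neither a Thurston obstruction nor a connecting arc. The holomorphic map is unique up to Möbius conjugation.*

In finite degree this is the main theorem of [CT1] together with its parabolic extension in [CT2]. Our proof uses neither of these, nor Thurston's theorem. Existence is proved in five steps.

1. Remove a forward invariant set $Y$ that contains all but finitely many points of $P$. It suffices to find a holomorphic model outside $Y$ (Prop. 2.3).
2. *Unfold* $G$ along $G^{-1}(\partial Y)$ into a covering $F$ of a finitely punctured sphere (Prop. 4.1).
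3. Show that an obstruction for $F$ gives an obstruction or a connecting arc for $G$ (Prop. 4.2).
4. Show that the pullback map of an unobstructed $F$ has a fixed point (Thm. 3.2).
5. Turn this fixed point into a holomorphic model (§4.4).

**Remarks.** The main new point is the unfolding. It replaces infinitely many marked points by finitely many, at the cost of a domain that omits an open set. The postsingularly finite theorems quoted above do not apply to such domains, so we prove the version we need.

The plan of that proof is the one used by van Strien [vS]: a foliation obtained from record times, a dichotomy between cylinders and minimal components, a limiting density along a Teichmüller ray, and rescaling of clusters of marked points (which goes back to [HSS]). His argument concludes with properties special to entire maps. We conclude with the horizontal foliation and cone angles.

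Maps with arbitrary domains were introduced by Epstein [E]. Trading parabolic points for repelling ones is a form of the plumbing of [CT2]. Proposition 4.2 is in the spirit of [PT].

We claim nothing about irrationally indifferent cycles, or about infinite singular orbits in the Julia set.

**Organization.** Step 1 is done in §2. In §3 we state Theorem 3.2, and in §4 we deduce existence from it. It is proved in §§5–6. Necessity and unicity are in §7. The appendix collects facts on quadratic differentials.

## 2. Reducing to a system outside a trap

### 2.1 Traps

A **trap** is a compact set $Y$, equal to the closure of its interior, with these properties:

- $G$ is holomorphic near $Y$, $G(Y)\subset Y$, and $Y\setminus\Pi$ lies in the basins.
- $A:=P\setminus Y$ is finite, and each component of $Y\setminus\Pi$ contains infinitely many points of $P$.
- $\partial Y\setminus\Pi$ is a finite union of disjoint piecewise smooth Jordan curves and open arcs, and it misses $P$.

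We use two shapes near $\Pi$.

- A *thin* trap coincides near $\Pi$ with a union of closed petals, and $G(Y)\subset\operatorname{int}Y\cup\Pi$.
- For a *wide* trap, the complement near $\Pi$ consists of half-strips $\{\operatorname{Re}w<0,\ |\operatorname{Im}w|<h\}$, one in each repelling direction. Here $w$ is a repelling Fatou coordinate with $w\circ G=w+1$. The horizontal edges of the half-strips are the *rails*. We require that $G$ map $Y$ into $\operatorname{int}Y$, except for $\Pi$ and the points of the rails with $\operatorname{Re}w\le-1$.

**Lemma 2.1.** *Wide traps exist. For any $U_0$ as above, there is a thin trap in $U_0\cup\Pi$ that misses any given compact subset of $\overline{\mathbb C}\setminus P$.*

*Proof.* Let $Y_0$ be a union of small closed petals and small closed discs about the attracting cycles, mapped into $\operatorname{int}Y_0\cup\Pi$. Compact subsets of a parabolic basin approach $\Pi$ along the attracting directions. Hence $K_0=P'\setminus(\Pi\cup\operatorname{int}Y_0)$ is compact, and the sets $K_{i+1}=G(K_i)\setminus\operatorname{int}Y_0$ are eventually empty.

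For decreasing $i$, add a small compact neighborhood of $K_i$ that is mapped into the interior of the set already built. After a small perturbation of the boundary, this is a thin trap.

To make it wide, add on each side of each petal a region $\{\pm\operatorname{Im}w\ge k(\operatorname{Re}w)\}$. Here $k$ equals a large constant $h$ on $(-\infty,0]$ and then decreases strictly to $h-1$. ∎

Given a trap, set $\Sigma=\overline{\mathbb C}\setminus(Y\cup A)$ and $\Sigma'=G^{-1}(\Sigma)$. Then $\Sigma'\subset\Sigma$, and $G:\Sigma'\to\Sigma$ is a covering. Both sets may be disconnected.

### 2.2 Quasi-regular maps and holomorphic models

**Lemma 2.2.** *$G$ is c-equivalent to a quasi-regular map.*

*Proof.* Write $G=g_0\circ\xi$. The map $\xi$ is conformal near a smoothly bounded compact neighborhood $Y^+$ of a trap. So it is isotopic rel $Y^+\cup A$ to a quasi-conformal map $\xi'$ [CT1, Appendix C]. Take $g_0\circ\xi'$. ∎

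From now on $G$ is quasi-regular. A **holomorphic model** is a pair $(\theta,\mu)$ such that:

- $\theta$ is quasi-conformal and isotopic to the identity rel $Y\cup A$;
- $\mu$ is a Beltrami differential vanishing on $Y$, with $\|\mu\|_\infty<1$;
- $G^*\mu=\theta^*\mu$ on $\Sigma'$.

**Proposition 2.3.** *If a holomorphic model exists, then $G$ is c-equivalent to a holomorphic map.*

*Proof.* This is the surgery of [CT1, §2]. The map $G_1=G\circ\theta^{-1}$ preserves $\mu$ on $Y$ and on $G_1^{-1}(\Sigma)$. Put $\nu=(G_1^n)^*0$ at the points whose $G_1$-orbit first enters $Y$ at time $n\geq0$, and $\nu=\mu$ elsewhere. Then $\nu$ is $G_1$-invariant.

Along almost every orbit, at most one step fails to preserve $\mu$, so $\|\nu\|_\infty<1$. Let $\phi$ integrate $\nu$ and fix $\infty$. Then $\phi\circ G_1\circ\phi^{-1}$ is holomorphic, and $(\phi,\phi\circ\theta)$ is a c-equivalence. ∎

## 3. Thurston-like theory for partial coverings

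Let $Z$ be a finite set with $\#Z\ge3$, and $S=\overline{\mathbb C}\setminus Z$. A **partial covering** is a quasi-regular covering map $F:V\to S$, where $V\subset S$ is open, non-empty and not dense. Multicurves in $S$, closed lifts and Thurston obstructions are defined as before.

A closed lift of an inessential curve bounds a disc or a punctured disc in $V$, so it is inessential.

We shall use Rickman's lemma [DH2, Lemma 2]. It says that a homeomorphism of the sphere which is quasi-conformal off a closed set, and agrees on that set with a quasi-conformal map, is quasi-conformal. The two derivatives agree almost everywhere on the set.

**Lemma 3.1.** *Let $F:V\to U$ be a quasi-regular covering between open subsets of the sphere, where $U$ is hyperbolic and bounded by finitely many points and disjoint quasi-circles. Let $h$ be quasi-conformal and isotopic to the identity rel $\overline{\mathbb C}\setminus U$. Then its lift $\tilde h$, extended by the identity off $V$, is quasi-conformal and isotopic to the identity rel $\overline{\mathbb C}\setminus V$.*

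*Proof.* After a quasi-conformal change of coordinate in the source, $F$ is holomorphic. By [EM], the isotopy can be chosen to move points a bounded hyperbolic distance in $U$. Its lift has the same property in $V$, so it extends continuously by the identity. Apply Rickman's lemma. ∎

For a Beltrami differential $\mu$, let $\sigma\mu$ be $F^*\mu$ on $V$ and $0$ elsewhere. By Lemma 3.1, $\sigma$ descends to the Teichmüller space $\mathcal T$ of $S$, and it does not increase the Teichmüller distance $d=\frac12\log K$.

The lift of a Teichmüller map is conformal on an open set, so it is not extremal. Therefore
$$d(\sigma\tau,\sigma\tau')<d(\tau,\tau')\qquad\text{for }\tau\ne\tau'.\tag{1}$$

**Theorem 3.2.** *If a partial covering has no Thurston obstruction, then $\sigma$ has a fixed point in $\mathcal T$.*

## 4. Unfolding

Fix a wide trap $Y$. If $\Pi=\emptyset$, every reference to rails and seams in this section can be ignored.

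### 4.1 Closing up the parabolic points

In each attracting direction, $Y$ is bounded by two rails. Collapse the part of $Y$ between them onto an arc, identifying $x+ih$ with $x-ih$. The quotient is a sphere $X$.

The image of $Y$ in $X$ consists of $\Pi$, a compact surface $D$ with piecewise smooth boundary, and open arcs joining $\Pi$ to $\partial D$. We call these arcs the *seams*. The *inner part* of a seam or rail is where $\operatorname{Re}w<-1$; the rest is the *outer part*.

The gluing maps are translations, so the complex structure of $\overline{\mathbb C}\setminus Y$ extends across the seams. A punctured neighborhood of each point of $\Pi$ becomes a half-cylinder, on which $G$ acts by translation. Extend the structure over $D$, and identify $X$ with a Riemann sphere.

Let $Z$ consist of $A$, $\Pi$, and three interior points of each component of $D$. Set
$$S=X\setminus Z,\qquad \Sigma_1=X\setminus(D\cup A\cup\Pi).$$
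So $\Sigma_1$ is the union of $\Sigma$ and the seams. Prolong the seams inside $D$ to disjoint arcs ending at points of $Z$.

Let $\overline\Sigma=\Sigma\cup(\partial Y\setminus\Pi)$, and let $V_0$ be the image in $X$ of $G^{-1}(\overline\Sigma)$. It is a bordered surface containing the inner parts of the seams. The map $G$ induces a local homeomorphism $V_0\to S$.

### 4.2 The unfolded covering

**Proposition 4.1.** *There is a partial covering $F:V\to S$ such that:*

- *(a) $V_0\subset V\subset S\setminus D$, and $F=G$ on $V_0$.*
- *(b) Each component of $V\setminus V_0$ is a disc or an annulus attached along one boundary component of $V_0$. We call it a free piece.*
- *(c) The union $V_1$ of the components of $F^{-1}(\Sigma_1)$ that meet $V_0$ misses the outer parts of the seams.*

*Proof.* **Step 1.** The natural map $\overline\Sigma\to S$ is $\pi_1$-injective on each component, because each component of $D$ contains marked points. Let $\widehat\Sigma\to S$ be the disjoint union of the corresponding covering spaces. Then $\overline\Sigma$ embeds in $\widehat\Sigma$.

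The complement has one piece $H_\beta$ for each component $\beta$ of $\partial Y\setminus\Pi$.

- If $\beta$ is closed, $H_\beta$ is an annulus of finite modulus.
- If $\beta$ is an arc, $H_\beta$ is a disc. Each end of $\beta$ then runs up a cusp. In the half-plane coordinate at that cusp, which is asymptotically affine in $w$, the end of $H_\beta$ is asymptotically a quadrant.

Choose disjoint one-sided collars $C_\beta\subset Y\setminus P$ along the curves $\beta$. For an arc, take the two ends of the collar to be sectors in the coordinate $w$. This is possible because $P$ approaches $\Pi$ along the attracting directions. Make the collars so thin that a component of $G^{-1}(C_\beta)$ meets $Y$ only if it is adjacent to a rail.

The identity on $\beta$ extends to a quasi-conformal map $C_\beta\to H_\beta$. Indeed, at each end this only requires mapping a sector to a quadrant.

Let $\Sigma^+$ be the union of $\overline\Sigma$ and the collars. We have obtained a quasi-regular covering $\chi:\Sigma^+\to S$ that is the natural map on $\overline\Sigma$. Since $\Sigma^+$ contains no singular value,
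$$\chi\circ G:\ G^{-1}(\Sigma^+)\longrightarrow S$$
is a quasi-regular covering. Its free pieces are the components of the sets $G^{-1}(C_\beta)$. If $\Pi=\emptyset$, this is $F$.

**Step 2.** The inner part of each rail is the beginning of a lift of a prolonged seam. This lift continues into a free piece and cuts off from it a disc disjoint from $\Sigma'$.

The two rails of one attracting direction give two lifts of the same arc, and $\Sigma'$ lies on opposite sides of them. Discard the two discs and glue along the two lifts. Doing this in every attracting direction gives an abstract covering of $S$ that contains $V_0$ and satisfies (b).

Only finitely many free pieces have changed. The others miss $Y$, so they are already embedded in $S\setminus D$, away from the seams. The changed ones have been joined into finitely many annuli of finite modulus and discs, each attached along a boundary component $b$ of $V_0$.

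If $b$ is an arc, its two ends are lifts of rails that were not glued, and there we keep the old embedding. The rest of $b$ is compact and piecewise smooth. So each new piece can be mapped quasi-conformally onto a collar of $b$ in $S\setminus D$, by the identity on $b$, and disjointly from the other pieces.

Such a piece meets $V_1$ only in the regions adjacent to the two unglued rail lifts. We choose the embedding so that these regions stay close to their rails, hence away from the seams. This gives (a) and (c). ∎

### 4.3 Obstructions for the unfolded covering

**Proposition 4.2.** *If $F$ has a Thurston obstruction, then $G$ has a Thurston obstruction or a connecting arc.*

*Proof.* Take an obstruction $\Gamma$ with irreducible matrix. Each of its curves is homotopic to a lift, and lifts miss $D$. So we may represent each $\gamma\in\Gamma$ in $\Sigma_1$, with the least possible number $n(\gamma)$ of crossings with the seams.

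We claim that every closed lift $\delta$ of $\gamma$ lies in $V_0$. There are two other possibilities.

- If $\delta$ crosses $\partial V_0$, it does so along an unglued lift of a rail. It then enters a disc cut off by a lift of a prolonged seam. It must leave across the same arc, forming a bigon. This contradicts the minimality of $n(\gamma)$.
- If $\delta$ lies in a free piece, that piece is an annulus, and $\gamma$ is parallel in $\Sigma_1$ to a boundary curve of $D$. Then $\gamma$ has a second lift, in $V_1$, homotopic to $\delta$ in $V$. But distinct lifts of an essential simple curve are never homotopic in the cover, as one sees from the geodesic representative.

This proves the claim.

Each point of a seam has exactly one preimage in the interior of $V_0$, and it lies on a seam. Thus if $n(\gamma)>0$, a closed lift of $\gamma$ has degree one and crosses the seams $n(\gamma)$ times. If $n(\gamma)=0$, closed lifts miss the seams. So $n$ does not increase under lifting, and by irreducibility it is constant on $\Gamma$.

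*Suppose $n=0$.* The curves of $\Gamma$ and their closed lifts lie in $\Sigma$, and they are lifts under $G$. Curves in $\Sigma$ that are homotopic in $S$ are homotopic in $\Sigma$. Each component of $Y$ contains infinitely many points of $P$, so $\Gamma$ is a multicurve rel $P$. It is a Thurston obstruction for $G$.

*Suppose $n>0$.* Cut the curves of $\Gamma$ at the seams, and prolong each resulting arc to $\Pi$ along the half-strips. This gives finitely many homotopy classes of arcs in $\Sigma$. They depend only on the classes of the curves, since the curves are in minimal position.

Call an arc trivial if it can be pushed into the end of a half-strip. If all arcs of $\gamma$ were trivial, then by minimality each would simply cross a half-strip, and $\gamma$ would be peripheral about a point of $\Pi$. So some class is non-trivial.

Every curve of $\Gamma$ is homotopic to a degree-one lift of a curve of $\Gamma$, and that lift is in minimal position. Trivial arcs lift to trivial arcs. Hence each non-trivial class is a $G$-lift of a non-trivial class in our finite set, and one of them is periodic.

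If its endpoints coincide, each of its sides contains a petal or a point of $P$. By condition (3), both sides meet $P$. So it is a connecting arc. ∎

### 4.4 Proof of existence using Theorem 3.2

Assume that $G$ has neither a Thurston obstruction nor a connecting arc. By Proposition 4.2 and Theorem 3.2, $\sigma$ has a fixed point $[\mu]$.

By Lemma 3.1, $\sigma\mu$ and $\sigma^2\mu$ are equivalent rel $X\setminus V$. So there are quasi-conformal maps $\phi_0,\phi_1$, isotopic rel $D\cup Z$, such that
$$g=\phi_0\circ F\circ\phi_1^{-1}$$
is holomorphic on $\phi_1(V)$. We must make them agree on the seams.

Let $\Phi=\phi_0\circ h$ be quasi-conformal and isotopic to $\phi_0$ rel $D\cup Z$. Lift $h$ through the covering $F:V_1\to\Sigma_1$, and put $\mathcal L\Phi=\phi_1\circ\tilde h$. This map is again isotopic to $\phi_0$ rel $D\cup Z$, and
$$g\circ\mathcal L\Phi=\Phi\circ F\ \text{ on }V_1,\qquad \mathcal L\Phi=\phi_1\ \text{ off }V_1.\tag{2}$$

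**Lemma 4.3.** *There is such a map $\Phi$ with $\mathcal L\Phi=\Phi$ on the seams.*

*Proof.* Put $\phi_n=\mathcal L^n\phi_0$. The map $F$ translates the seams by $1$. By (2) and Proposition 4.1(c), on the part $\operatorname{Re}w\ge-k$ of the seams, $\phi_n$ does not depend on $n\ge k$. The limit $\phi_\infty$ is injective on the open seams, and it conjugates $F$ to $g$ on their inner parts.

The map $g$ extends holomorphically to $\phi_0(\Pi)$, which it permutes with local degree one. These cycles are repelling. Indeed, near a cusp at $z=0$ the hyperbolic density has the form
$$\frac1{|z|\,(\log(r/|z|)+o(1))},$$
and by the Schwarz lemma $r$ is strictly smaller for $\phi_1(V)$ than for $\phi_0(S)$.

Take a disc neighborhood of $\phi_0(\alpha)$ or $\phi_1(\alpha)$, for a closed seam $\alpha$, containing no marked point other than the endpoint in $\phi_0(\Pi)$. The inverse branches of $g^k$ along the cycle are defined on this disc and form a normal family. They shrink to the cycle near that endpoint, hence locally uniformly on the whole disc.

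Consequently $\phi_\infty$ is continuous at $\Pi$. Moreover, $\phi_k(\alpha)$ and $\phi_\infty(\alpha)$ differ only by tails that shrink to $\phi_0(\Pi)$. So the arcs $\phi_\infty(\alpha)$ are simple, disjoint and homotopic to the arcs $\phi_0(\alpha)$, with the same cyclic order.

Modulo the dynamics, the sector between two adjacent seams near $\Pi$ is an annulus, and so is the sector between their images. Locally, $\phi_\infty$ is the restriction of some $\phi_n$. Hence it extends to a quasi-conformal conjugacy near $\Pi$.

Homotopic systems of disjoint arcs are ambient isotopic. So $\phi_\infty$ extends further to a quasi-conformal map $\Phi$ isotopic to $\phi_0$ rel $D\cup Z$. By (2) and uniqueness of path lifting, $\mathcal L\Phi=\phi_\infty$ on the seams. ∎

The map $\theta=\Phi^{-1}\circ\mathcal L\Phi$ fixes $D$, $Z$ and the seams pointwise, and it is isotopic to the identity rel $D\cup Z$. Cutting along the seams induces an injection of mapping class groups. So the isotopy can be chosen to fix the seams as well.

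Transfer $\theta$ to $\overline{\mathbb C}\setminus Y$, and extend it by the identity on $Y$. It is quasi-conformal by Rickman's lemma. Let $\mu$ now be the Beltrami coefficient of $\Phi$ on $\Sigma$, and $0$ on $Y$. By (2), $G^*\mu=\theta^*\mu$ on $\Sigma'$. So $(\theta,\mu)$ is a holomorphic model, and Proposition 2.3 applies. ∎

## 5. Proof of Theorem 3.2

Let $\tau_0=[0]$. Let $q$ be a quadratic differential of norm one on $\tau_0$, with natural coordinates $x+iy$. Its *ray* $r(t)=[\mu_t]$ has conformal coordinates $e^tx+ie^{-t}y$. Its vertical foliation $\mathcal F=|dx|$ satisfies $\operatorname{Ext}_{r(t)}\mathcal F=e^{-2t}$.

### 5.1 Limit rays

**Lemma 5.1.** *Suppose that $\sigma$ has no fixed point. Then there are unit differentials $q_m$, $m\ge0$, with vertical foliations $\mathcal F_m$ and rays $r_m$, such that for all $k,l,m\geq0$ and $t\geq0$,*
$$\operatorname{Ext}_{\sigma^kr_m(t)}\mathcal F_l\le C_{klm}\,e^{-2t}.\tag{3}$$
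*The constant is $1$ when $k=m$ and $l=0$.*

*Proof.* Put $\tau_n=\sigma^n\tau_0$, $a_n=d(\tau_0,\tau_n)$ and $\delta=a_1$. The numbers $d(\tau_n,\tau_{n+1})\le\delta$ are non-increasing. A limit point $\tau$ of the orbit would therefore satisfy $d(\tau,\sigma\tau)=d(\sigma\tau,\sigma^2\tau)$, and it would be fixed by (1). So $a_n\to\infty$.

Consider the times $N$ with $a_N=\max_{n\le N}a_n$. Let $q_{m,N}$ direct the geodesic from $\tau_0$ to $\tau_{N-m}$, with foliation $\mathcal F_{m,N}$ and ray $r_{m,N}$. For fixed $t$ and large $N$,
$$d\big(\sigma^kr_{m,N}(t),\tau_{N-l}\big)\le a_{N-m}-t+|k-m+l|\,\delta.$$
Since $\operatorname{Ext}_{\tau_{N-l}}\mathcal F_{l,N}=e^{-2a_{N-l}}$, fact (A1) of the appendix gives
$$\operatorname{Ext}_{\sigma^kr_{m,N}(t)}\mathcal F_{l,N}\le\exp2\big(a_{N-m}-a_{N-l}+|k-m+l|\,\delta-t\big).$$
We have $a_{N-m}-a_{N-l}\le|m-l|\,\delta$, and $a_{N-m}\le a_N$. Pass to a subsequence along which every $q_{m,N}$ converges. ∎

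### 5.2 Cylinders

**Lemma 5.2.** *Suppose that the vertical foliation of $q$ consists of cylinders with cores $\gamma'$ and moduli $M_{\gamma'}$. For every essential curve $\gamma$ and every $m\geq1$,*
$$\limsup_{t\to\infty}\frac{e^{-2t}}{\operatorname{Ext}_{\sigma^mr(t)}\gamma}\le Q:=\sum_{\gamma',\delta}\frac{M_{\gamma'}}{\deg(F^m:\delta\to\gamma')},$$
*where $\delta$ runs over the closed lifts of $\gamma'$ under $F^m$ that are homotopic to $\gamma$.*

*Proof.* Let $O$ be the preimage under $F^m$ of the open cylinders. It is a union of cylinders and infinite strips, with coordinates $x,y$. The structure $\sigma^m\mu_t$ is stretched on $O$. Almost everywhere on the closed set $\Lambda=S\setminus O$, it does not depend on $t$.

Let $\lambda$ be the hyperbolic metric of $(S,\sigma^m0)$, and fix $\varepsilon>0$. Define five length elements.

- $\omega_1=|dy|/(\text{circumference})$ on each cylinder of $O$ homotopic to $\gamma$.
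- $\omega_2=\varepsilon\lambda$.
- $\omega_3=\varepsilon_i|dy|/(1+|y|)$ on the $i$-th strip. The $\varepsilon_i>0$ are so small that the total square integral is less than $\varepsilon^2$.
- $\omega_4=\lambda/\ell_\lambda(\gamma)$ on an open neighborhood $N$ of $\Lambda$. The neighborhood is so small that $N\setminus\Lambda$ has $\omega_4$-area less than $\varepsilon^2$.
- $\omega_5=n\kappa|dx|$ on $O$, where $\kappa>0$ is continuous and square integrable.

We claim that for large $n$, every rectifiable curve homotopic to $\gamma$ has length at least $1$ for $\omega=\sum\omega_i$. Otherwise take counterexamples $\alpha_n$. Their hyperbolic lengths are bounded, so a subsequence converges uniformly to a closed curve $\alpha$ homotopic to $\gamma$. Because of $\omega_5$, the coordinate $x$ is locally constant along $\alpha\cap O$. There are three cases.

- If $\alpha\subset\Lambda$, then $\alpha_n\subset N$, and its $\omega_4$-length is at least $1$.
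- If $\alpha$ meets a cylinder, it stays on one closed leaf, which is then homotopic to $\gamma$. So $\alpha_n$ has $\omega_1$-length at least $1$.
- If $\alpha$ meets a strip, it must leave the strip, since it is essential. It then runs along a half-leaf, and the $\omega_3$-length of $\alpha_n$ tends to infinity.

Each case is a contradiction, which proves the claim.

In the structure $\sigma^m\mu_t$, the $L^2$ norm of $\omega_1$ is $e^t\sqrt Q$. The norms of $\omega_2,\omega_3,\omega_4$ are $O(\varepsilon e^t)$ plus a constant independent of $t$. The norm of $\omega_5$ is $O(ne^{-t})$.

By the length–area inequality, an annulus homotopic to $\gamma$ has modulus at most $\|\omega\|^2$. Let $t\to\infty$, and then $\varepsilon\to0$. ∎

### 5.3 Conclusion

Suppose that $\sigma$ has no fixed point. If some $\mathcal F_m$ has a minimal component, then (3) and Proposition 6.1 below give an obstruction.

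Otherwise every $\mathcal F_m$ is a weighted multicurve. By (A1) and (3) with $k=0$, we have $i(\mathcal F_l,\mathcal F_m)=0$. So all their curves together form one multicurve $\Gamma_0$.

Apply Lemma 5.2 to (3) with $k=1$ and $l=m$. It shows that each curve of $\Gamma_0$ is homotopic to a closed lift of a curve of $\Gamma_0$. The multicurves formed by the essential closed lifts of $\Gamma_0$ under $F^n$ therefore increase with $n$. They stabilize at a multicurve $\Gamma$, and lifting by $F^m$ is described by $T_\Gamma^m$.

Fix a curve $\gamma$ of $\mathcal F_0$, with weight $h$. By Lemma 5.2 and (3) with $k=m$ and $l=0$,
$$\sum_{\gamma'}T^m_\Gamma(\gamma,\gamma')\,M^{(m)}_{\gamma'}\ge h^2\qquad\text{for all }m\geq1,$$
where $M^{(m)}_{\gamma'}$ are the moduli of the cylinders of $q_m$. These are at most $1/\operatorname{Ext}_{\tau_0}\gamma'$, uniformly in $m$. So $T_\Gamma^m\not\to0$, and $\Gamma$ is an obstruction. ∎

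## 6. Minimal components

**Proposition 6.1.** *Let $q$ be a unit differential with ray $r$, whose vertical foliation $\mathcal F$ has a minimal component. If $\operatorname{Ext}_{\sigma r(t)}\mathcal F=O(e^{-2t})$, then $F$ has a Thurston obstruction.*

Let $\mathcal H$ be the horizontal foliation of $q$. Let $q_t$ be the stretched differential on $r(t)$. Its vertical and horizontal foliations are $e^t\mathcal F$ and $e^{-t}\mathcal H$.

On $(S,\sigma\mu_t)$, let $\varphi_t$ be the differential with vertical foliation $e^t\mathcal F$, and $\eta_t$ the differential with horizontal foliation $e^{-t}\mathcal H$. Let $dA$ be the spherical area off $V$, and the area form $|F^*q|=|F^*q_t|$ on $V$.

### 6.1 Alignment

**Lemma 6.2.** *The norms of $\varphi_t$ and $\eta_t$ are bounded. For $\kappa_t=\varphi_t$ and for $\kappa_t=\eta_t$,*
$$\int_V\Big(\operatorname{Im}\sqrt{\kappa_t/F^*q_t}\Big)^2dA+\int_{S\setminus V}|\kappa_t|\longrightarrow0.\tag{4}$$
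*The functions $\rho_t=(|\varphi_t|/dA)^{1/2}$ converge in $L^2(dA)$.*

*Proof.* Write the vertical foliation of $\varphi_t$ as $e^t|du|$. In the structure at time $s$, the foliation $e^s|du|$ has density
$$\rho_{s,t}=(u_x^2+e^{4s}u_y^2)^{1/2}\ \text{ on }V,\qquad \rho_{s,t}=e^s|\nabla u|\ \text{ off }V.$$
For $s\le t$ we have $\rho_{s,t}\le\rho_{t,t}=\rho_t$.

Put $E(t)=\|\varphi_t\|=\|\rho_t\|_2^2$, which is bounded by hypothesis. By (A3), $E(s)\le\langle\rho_{s,t},\rho_s\rangle$. Hence
$$E(s)\le\|\rho_{s,t}\|_2^2\le E(t),$$
and $E$ increases to a finite limit. Furthermore
$$\|\rho_{s,t}-\rho_s\|_2^2\le\|\rho_{s,t}\|_2^2-E(s),\qquad \|\rho_t-\rho_{s,t}\|_2^2\le E(t)-\|\rho_{s,t}\|_2^2.$$
So $\rho_t$ is Cauchy. Taking $s=t-1$ gives
$$(1-e^{-4})\int_Ve^{4t}u_y^2\,dA+(1-e^{-2})\int_{S\setminus V}|\varphi_t|\le E(t)-E(t-1)\to0.$$
This is (4) for $\varphi_t$.

Write the horizontal foliation of $\eta_t$ as $e^{-t}|dv|$. At time $s$, the foliation $e^{-s}|dv|$ has energy
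$$\int_V(e^{-4s}v_x^2+v_y^2)\,dA+e^{-2s}\int_{S\setminus V}|\nabla v|^2dA,$$
which is non-increasing in $s$. By (A3), $\|\eta_t\|$ is non-increasing too. Taking $s=t+1$ bounds the left side of (4) by a constant times $\|\eta_t\|-\|\eta_{t+1}\|$, which tends to $0$. ∎

### 6.2 Visible pieces

We use the *pieces* of a sequence in $\mathcal T$, described in the appendix. Call a piece of $r(t_j)$ **visible** if the limit of $q_{t_j}$ on it is not zero. A visible piece has at least four punctures. We pass to subsequences without comment.

**Lemma 6.3.** *(a) If a fixed Euclidean disc embeds isometrically in every $(S,q_{t_j})$, then the embeddings converge to an embedding in a visible piece.*

*(b) There are times $t_j\to\infty$ for which a visible piece exists.*

*Proof.* (a) Normalize the sphere so that the embedding fixes $0$ with derivative $1$, and a marked point is at $\infty$. By Koebe's theorem, the embeddings converge to a univalent map. The limit of $q_{t_j}$ is then non-zero, and it is integrable by Fatou's lemma. So it has at least four poles, and the normalization defines a visible piece.

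(b) Take a short horizontal segment in the minimal component. The first return map cuts that component into a bounded number of rectangles. One of them has definite area. It becomes a square at some time $t$, and $t\to\infty$ as the segment shrinks. Apply (a). ∎

Fix such times. Write $q_j,\varphi_j,\eta_j,\rho_j$ for the objects at time $t_j$. Denote the limits of the three differentials on a piece by $q_\infty,\varphi_\infty,\eta_\infty$.

**Lemma 6.4.** *For each visible piece $R$, there is a piece $R^+$ of $\sigma r(t_j)$ that represents the same subsurface of $S$. On it $\varphi_\infty\ne0$. The differentials $\varphi_\infty$ on $R^+$ and $q_\infty$ on $R$ have equal cone angles at corresponding punctures.*

*Proof.* Let $\ell_j$ denote the $q_j$-length of a homotopy class. By (A1) and Lemma 6.2,
$$\ell_j(\alpha)\le i(\alpha,e^{t_j}\mathcal F)+i(\alpha,e^{-t_j}\mathcal H)\le C\,(\operatorname{Ext}_{\sigma r(t_j)}\alpha)^{1/2}.\tag{5}$$
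A fixed curve $\beta\subset R$ has a collar of definite flat width. So for all curves $\alpha$,
$$i(\alpha,\beta^j)\le C_\beta\,\ell_j(\alpha).\tag{6}$$

Choose finitely many curves $\beta$ that fill $R$. By (5) and (6), the curves $\beta^j$ are disjoint from the short curves of $\sigma r(t_j)$. Hence they lie in a single piece $R^+$.

By (5) and (6) again, they have bounded intersection with a fixed filling system of $R^+$. So along a subsequence, the inclusion of subsurfaces is a fixed isotopy class of embeddings $\iota:R\to R^+$.

Apply Lemma A.1 to both sequences. For every curve $\beta\subset R$:

- the vertical foliation of $\varphi_\infty$ gives $\iota\beta$ the same intersection number as that of $q_\infty$ gives $\beta$;
- the horizontal foliation of $\eta_\infty$ gives $\iota\beta$ the same intersection number as that of $q_\infty$ gives $\beta$.

In particular $\varphi_\infty$ and $\eta_\infty$ are non-zero. By (4) they have the same argument everywhere, so $\eta_\infty=c\,\varphi_\infty$ for a constant $c>0$.

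If $\beta$ is peripheral in $R$, both intersection numbers vanish. Then $\iota\beta$ has zero $\varphi_\infty$-length, and it is peripheral in $R^+$. Thus $\iota$ is isotopic to a homeomorphism.

The vertical foliations of $\varphi_\infty$ and $q_\infty$ agree, and their horizontal foliations are proportional. By (A4), the two flat surfaces differ by an affine stretch, which preserves cone angles. ∎

**Lemma 6.5.** *For each visible piece $R$, there are a visible piece $R_1$ and a non-constant rational map $f$, from the sphere of $R^+$ to the sphere of $R_1$, such that $\varphi_\infty=c\,f^*q_\infty$ with $c>0$. The map $f$ sends each puncture $a$ of $R^+$ to a puncture of $R_1$. For large $j$, the curve $\partial^j_{f(a)}$ has a closed $F$-lift of degree $\deg_af$ homotopic to $\partial^j_a$.*

*Proof.* The $L^2$ convergence of $\rho_j$ has two consequences, uniformly for large $j$.

- (i) The $|\varphi_j|$-mass of the set where $\rho_j\notin[1/L,L]$ is small when $L$ is large.
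- (ii) The $|\varphi_j|$-mass of $F^{-1}(E)$ is small when the $q$-area of $E$ is small.

The $\varepsilon$-neighborhood of the zeros and punctures of $q_j$ has area $O(\varepsilon^2)$. Fix a closed disc $B\subset R^+$ containing no zero of $\varphi_\infty$. By (i), (ii) and (4), there are constants $L,\varepsilon$ and points $z_j\in B\cap V$ such that $\rho_j(z_j)\in[1/L,L]$ and $F(z_j)$ lies outside that neighborhood.

*Finding $R_1$.* Let $e_j$ be the locally isometric map from the Euclidean $\varepsilon$-disc into $(S,q_j)$, with $e_j(0)=F(z_j)$ and $e_j^*q_j=d\zeta^2$. Let $g_j$ be its $F$-lift with $g_j(0)=z_j$.

In the coordinate of $R^+$, the maps $g_j$ omit three points that stay apart. Their derivatives at $0$ are bounded above and below. So they converge to a map that is univalent on a smaller disc $\Delta$, and $g_j(\Delta)$ has definite $|\varphi_j|$-mass. By (ii), $e_j(\Delta)$ has definite area.

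If $e_j$ identified two points very close to $0$, it would be invariant under a short translation, and $e_j(\Delta)$ would have small area. So $e_j$ is injective on a fixed disc. Lemma 6.3(a) provides a visible piece $R_1$.

*Constructing $f$.* The branches $h_j=g_j\circ e_j^{-1}$ of $F^{-1}$ converge on a disc $\Delta_1\subset R_1$ to a univalent map $h$. By (4), the holomorphic function $h^*\varphi_\infty/q_\infty$ is non-negative. So it is a constant $c>0$.

By the theorems of Montel, Vitali and Hurwitz, the continuations of $h_j$ along any fixed path in $R_1$ converge to a continuation of $h$. This continuation takes values in $R^+$ and satisfies the same identity.

Distinct branches of $F^{-1}$ over $\Delta_1$ have disjoint images. Each branch reached along a fixed loop has $|\varphi_j|$-mass tending to $c\int_{\Delta_1}|q_\infty|$. So there is a number $n_0$ such that any fixed finite set of loops produces at most $n_0$ branches, for large $j$. Apply this to the words of length at most $n_0+1$ in generators of $\pi_1(R_1)$. It follows that the whole monodromy orbit of $h_j$ has at most $n_0$ elements.

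Along a subsequence the monodromy is constant. It defines a finite covering $\pi:\widetilde R\to R_1$, and $h$ becomes a map $\widetilde R\to R^+$. This map is injective, being a non-constant limit of injective maps. So it extends to an isomorphism between the compactification of $\widetilde R$ and the sphere.

Put $f=\pi\circ h^{-1}$. A puncture $a$ of $R^+$ is not in $h(\widetilde R)$, so $f(a)$ is a puncture. The last assertion follows from the convergence of $h_j$ along a small circle about $f(a)$. ∎

### 6.3 Proof of Proposition 6.1

Lemmas 6.4 and 6.5 define a self-map $a\mapsto f(a)$ of the finite set of punctures of visible pieces. The cone angles of $q_\infty$ satisfy
$$\operatorname{angle}(a)=\deg_af\cdot\operatorname{angle}(f(a)).$$
Hence $\deg_af=1$ along every cycle.

Call $a$ *compound* if $\partial_a^j$ is essential in $S$. Closed lifts of inessential curves are inessential, so $f$ sends compound punctures to compound punctures.

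The piece $R_1$ of Lemma 6.5 has a compound puncture. Otherwise it would represent all of $S$, and a component of $V$ would cover $S$ with finite degree. That component would be a sphere minus finitely many points, whereas $V$ is not dense.

So there is a cycle of compound punctures. For large $j$, their curves $\partial_a^j$ determine a multicurve in which every curve is homotopic to a degree-one lift of a curve of the multicurve. Every row sum of its matrix is at least $1$, so it is a Thurston obstruction. ∎

## 7. Necessity and unicity

Thurston obstructions and connecting arcs are preserved by c-equivalence. Let $g$ be holomorphic and geometrically finite, with $P'\ne\emptyset$. If $Y$ is a thin trap for $g$, then
$$g^{-1}(\operatorname{int}Y)\ \text{ meets every component of }\Sigma.\tag{7}$$

**There is no Thurston obstruction.** We adapt [Mc, Appendix B]. Suppose that $T_\Gamma v\ge v$ for some non-zero vector $v\ge0$, and discard the curves where $v$ vanishes. Choose a thin trap that misses $\Gamma$.

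By Strebel's theorem [St, §21], each component of $\Sigma$ meeting $\Gamma$ carries an integrable differential whose cylinders are homotopic to the curves $\gamma$ in it and have moduli $sv_\gamma$. The number $s>0$ depends on the component.

Choose the component where $s$ is least. Let $q$ be its differential, with circumferences $\ell_\gamma$. The lifts of all the cylinders are disjoint annuli. By the length–area inequality, those in the chosen component have total $q$-area at least
$$\sum\ell_\gamma^2\,s\,(T_\Gamma v)_\gamma\ \ge\ \sum\ell_\gamma^2\,s\,v_\gamma=\|q\|.$$
But by (7) they omit an open set. This is a contradiction.

**There is no connecting arc.** Suppose that $\beta$ is one. After doubling $k$ if necessary, it has successive lifts $\beta_n$ under $g^{nk}$, each isotopic to $\beta$ with the same endpoints.

Near an endpoint $p$, the arc $\beta$ avoids the petals. So the inverse branches fixing $p$ converge to $p$ uniformly on that end. On a simply connected neighborhood of the rest of $\beta$, the branches omit $P$ and form a normal family. So they converge to $p$ there as well.

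Thus both endpoints equal $p$, and $\beta_n$ shrinks to $p$. Since $\beta_n$ avoids the petals, its small side contains no petal, and hence no point of $P$. This contradicts the definition of a connecting arc.

**Unicity.** Let $(\phi,\psi)$ be a c-equivalence between two holomorphic maps. Take a thin trap $Y\subset U_0\cup\Pi$.

Near $p\in\Pi$, the map $\phi$ is a translation in Fatou coordinates on each petal. So it extends conformally to a wider sector, where its derivative tends to a non-zero limit that is the same for all petals at $p$. Interpolating between adjacent sectors gives a map whose dilatation tends to $1$ at $p$ (compare [CT2, §3]).

Hence the isotopy class of $\phi$ rel $Y\cup A$ contains a quasi-conformal map whose dilatation tends to $1$ at the boundary of $\Sigma$.

Choose $\phi_0$ in this class, extremal on each component of $\Sigma$, and let $K$ be its dilatation. Suppose that $K>1$. By Strebel's frame mapping theorem [GL], on a component where $K$ is attained, every extremal map has constant dilatation $K$.

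The lift $\psi_0$ of $\phi_0$ lies in the same class and has dilatation at most $K$, so it is extremal on that component. But by (7) it is conformal on an open subset of it.

Therefore $K=1$. Then $\phi_0$ and $\psi_0$ are Möbius maps that agree on $P$. They coincide, and they conjugate the two maps. This completes the proof of Theorem 1.1. ∎

## Appendix A. Quadratic differentials

We use the following facts on a finitely punctured sphere; see [GL, GM, HM, Ke, St].

**(A1)** Extremal length and intersection number are continuous. They satisfy
$$\operatorname{Ext}_{\tau'}\le e^{2d(\tau,\tau')}\operatorname{Ext}_\tau,\qquad i(\mathcal F,\mathcal F')^2\le\operatorname{Ext}_\tau\mathcal F\cdot\operatorname{Ext}_\tau\mathcal F'.$$
For a curve $\gamma$, the number $1/\operatorname{Ext}\gamma$ is the largest modulus of an annulus homotopic to $\gamma$. If $\gamma$ has weight $h$ in $\mathcal F$, then $h^2\operatorname{Ext}\gamma\le\operatorname{Ext}\mathcal F$.

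**(A2)** Each measured foliation $\mathcal F$ is the vertical foliation of a unique integrable holomorphic differential $\varphi$ on $\tau$, and $\|\varphi\|=\operatorname{Ext}_\tau\mathcal F$. Its leaves split into finitely many cylinders and minimal components.

**(A3)** (Minimal norm property.) Let $|du|$ be the vertical foliation of a differential for another, quasi-conformally related, structure. If $|du|$ represents the vertical foliation of $\varphi$, then
$$\|\varphi\|\le\int|du|\,|\varphi|^{1/2}.$$
To see this, suppose first that $\varphi'$ has closed horizontal leaves. Integrating along them shows that $\int|du|\,|\varphi'|^{1/2}$ is at least the intersection number of $|du|$ with the horizontal foliation of $\varphi'$. Such differentials are dense, so we may let $\varphi'\to\varphi$.

**(A4)** A differential, together with its marked surface, is determined by its vertical and horizontal foliations.

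**Pieces.** Let $\tau_j$ be a sequence in $\mathcal T$. A *piece* is given by uniformizing maps $\xi_j$ such that $\xi_j|_Z$ converges and the limit set has at least three points. We denote by $R$ the complement of that limit set. A curve $\beta\subset R$ gives curves $\beta^j=\xi_j^{-1}(\beta)$ in $S$. For a small circle about a puncture $a$, we write $\partial_a^j$.

By the thick–thin decomposition, a subsequence has finitely many pieces up to Möbius changes. They represent the complementary subsurfaces of the multicurve formed by the essential curves $\partial_a^j$. These *short* curves have extremal length tending to $0$, and each $\beta^j$ has bounded extremal length. Differentials $\varphi_j$ of bounded norm subconverge on each piece to an integrable differential $\varphi_\infty$.

**Lemma A.1.** *For a fixed simple closed curve $\beta\subset R$, the intersection number of $\beta^j$ with the vertical (or horizontal) foliation of $\varphi_j$ converges to that of $\beta$ for $\varphi_\infty$.*

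*Proof.* A fixed representative of $\beta$ gives the upper bound. For the lower bound we may assume that $\varphi_\infty\ne0$.

The flat geodesic of $\beta^j$ realizes the intersection number, and it has bounded length. Take fixed discs about the punctures and zeros of $\varphi_\infty$, and much smaller concentric discs of radius $\varepsilon$. The number of visits to the fixed discs that reach the $\varepsilon$-discs is bounded, independently of $\varepsilon$.

In each such visit, replace the part between the first and last points in the $\varepsilon$-disc by a path inside that disc. Give the new path the same winding about one chosen marked point of the cluster, if there is one. It can be taken of small $\varphi_\infty$-length, by doing the winding close to the puncture.

The resulting curve is homotopic to $\beta$ in $R$. Outside the $\varepsilon$-discs, $\varphi_j/\varphi_\infty\to1$ uniformly. Let $j\to\infty$, and then $\varepsilon\to0$. ∎
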